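\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}

\begin{document}
\title[Near tilings by Lee spheres]{Near tilings of $\Z^n$ by Lee spheres of radius 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Leung and Zhou proved that Lee spheres of radius $2$ admit no lattice tiling of $\Z^n$ for $n\geq3$. We show that, for large $n$, every lattice fails to tile by more than $n/10$ cosets, counted with multiplicity. In the opposite direction, we construct lattice coverings whose density tends to $1$. Consequently, the largest abelian Cayley graph of degree $d$ and diameter $2$ has $(\frac12+o(1))d^2$ vertices, yet for large $d$ it misses the abelian Cayley Moore bound by more than $d/20$. The construction also gives binary linear codes of covering radius $2$ with density tending to $1$.
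\end{abstract}
\keywords{Golomb-Welch conjecture; Lattice covering; Lattice packing; Degree-diameter problem; Covering code.}
\maketitle

\section{Introduction}
The \emph{Lee sphere} of radius $r$ in $\Z^n$ is the set
\[S(n,r)=\Big\{x\in\Z^n:\sum_{i=1}^n|x_i|\leq r\Big\}.\]
Let $\Lambda$ be a sublattice of $\Z^n$ of finite index $\det\Lambda$. The translates $S(n,r)+c$ with $c\in\Lambda$ form a \emph{lattice packing} if they are disjoint, a \emph{lattice covering} if their union is $\Z^n$, and a \emph{lattice tiling} if both hold. Their \emph{density} is $|S(n,r)|/\det\Lambda$.

Golomb and Welch \cite{GW} conjectured that no translates of $S(n,r)$ tile $\Z^n$ when $n\geq3$ and $r\geq2$. Building on \cite{ZhangZhou}, Leung and Zhou \cite{LZ} proved this for lattice tilings with $r=2$. In two recent preprints, Chen, Huang and Luo settled the lattice case for all radii \cite{CHL1} and then the whole conjecture \cite{CHL2}.

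These results leave open how close to a tiling one can come. We study this question for $r=2$, where $|S(n,2)|=2n^2+2n+1$. Define the \emph{defect} of $\Lambda$ by
\[\delta(\Lambda)=\sum_{g\in\Z^n/\Lambda}\Big|\,|g\cap S(n,2)|-1\Big|.\]
It vanishes precisely for tilings. It equals $\det\Lambda-|S(n,2)|$ for a packing and $|S(n,2)|-\det\Lambda$ for a covering.

The theorem of Leung and Zhou says that $\delta(\Lambda)\geq1$ for $n\geq3$. Packings of defect $1$ were studied by Xu and Zhou \cite{XuZhou}, and Zhou and Zhou \cite{ZhouZhou} showed that they exist for only finitely many $n$. The density gap obtained by compactness in \cite{CHL2} comes with no estimate. We know of no earlier lower bound for the defect that grows with $n$. Our first result is a linear one.

\begin{theorem}\label{th:lower}
For all sufficiently large $n$, every sublattice $\Lambda$ of finite index in $\Z^n$ satisfies
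\[\delta(\Lambda)>n/10.\]
\end{theorem}

Together with \cite{LZ} for the finitely many remaining dimensions, this gives an absolute constant $c>0$ such that $\delta(\Lambda)\geq cn$ for every $n\geq3$.

The strongest statement of this kind would be $\delta(\Lambda)\geq cn^2$, which would keep the density of lattice packings and coverings away from $1$. Our second result disproves it.

\begin{theorem}\label{th:upper}
For every $n\geq 2$ there is a lattice covering of $\Z^n$ by $S(n,2)$ of density
\[1+O\big((\log n)^{-1/12}\big).\]
\end{theorem}

Both theorems bear on the \emph{degree-diameter problem}; see the survey \cite{MS}. Let $AC(d,2)$ be the largest order of an abelian Cayley graph of degree $d$ and diameter $2$. The \emph{abelian Cayley Moore bound} is $AC(d,2)\leq d^2/2+d+1$ \cite{DF}, and it is strict for even $d\geq6$ \cite{LZ}. The leading constant has been unknown. Pott and Zhou \cite{PZ} proved $AC(d,2)\geq(\frac{25}{64}-o(1))d^2$, and $AC(d,2)\geq\frac49d^2$ along a sparse sequence of degrees. We know of no earlier construction with a constant above $\frac49$. Our proofs determine the constant and improve the upper bound, for odd as well as even degrees.

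\begin{corollary}\label{cor:AC}
For all sufficiently large $d$,
\[\Big(\frac12-O\big((\log d)^{-1/12}\big)\Big)d^2\leq AC(d,2)<\frac{d^2}2+\frac{19}{20}d+1.\]
In particular, $AC(d,2)\sim d^2/2$.
\end{corollary}

The construction also applies to the Hamming metric. A binary linear code of length $n$, codimension $m$ and covering radius $2$ has density $(1+n+\binom n2)/2^m\geq1$. Problem 40 of Green \cite{Green} involves the lower limit $f(2)$ of these densities as $m\to\infty$. The value $1$ is known to be approached by nonlinear codes \cite{Struik}, while the record for linear codes is $f(2)\leq2601/2048$, due to Davydov, Marcugini, Pambianco and Wu \cite{DMPW}.

\begin{corollary}\label{cor:code}
For odd $m\to\infty$, there are binary linear codes of codimension $m$, covering radius $2$ and length $(1+o(1))2^{(m+1)/2}$. Hence $f(2)=1$.
\end{corollary}

Section \ref{sec:pre} restates the problem in terms of symmetric subsets of finite abelian groups. Theorem \ref{th:lower} is proved in Section \ref{sec:lower}. Section \ref{sec:upper}, which does not depend on Section \ref{sec:lower}, contains the construction.

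\section{Preliminaries}\label{sec:pre}
Let $G$ be a finite abelian group, written additively. Let $T\subseteq G$ satisfy $0\in T=-T$, and put $k=|T|$. For $g\in G$, let $\rho(g)$ be the number of multisets $\{t,t'\}$ of elements of $T$ with $t+t'=g$. Put
\[\delta=\delta(T)=\sum_{g\neq0}|\rho(g)-1|,\]
and let $a=a(T)$ be the number of elements of order $2$ in $T$. For an integer $m$ we write $mG=\{mg:g\in G\}$ and $G[m]=\{g\in G:mg=0\}$.

\begin{lemma}\label{lm:basic}
The following statements hold.
\begin{enumerate}[label=(\alph*)]
\item $|G|=(k^2+1-a)/2+\varepsilon$ with $|\varepsilon|\leq\delta$. If $T+T=G$, then $\varepsilon=-\delta$.
\item For $A\subseteq G\setminus\{0\}$, at most $2|A|+2\delta$ pairs $(t,t')\in T\times T$ satisfy $t'-t\in A$.
\item For every nontrivial character $\chi$ of $G$, the sum $\chi(T)=\sum_{t\in T}\chi(t)$ satisfies $|\chi(T)|^2\leq2k+2\delta$.
\end{enumerate}
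\end{lemma}
\begin{proof}
There are $k(k+1)/2$ multisets $\{t,t'\}$, and $(k+1+a)/2$ of them have sum $0$. Hence $\sum_{g\neq0}\rho(g)=(k^2-1-a)/2$, which gives (a). Since $T=-T$, the number of pairs in (b) is at most $2\sum_{g\in A}\rho(g)\leq2|A|+2\delta$. Finally, (c) follows from
\[\chi(T)^2=k-2+2\sum_{g\neq0}(\rho(g)-1)\chi(g)-\sum_{s\in T,\ 2s\neq0}\chi(2s).\qedhere\]
\end{proof}

\begin{lemma}\label{lm:lattice}
Let $\varphi:\Z^n\to G=\Z^n/\Lambda$ be the quotient map. Then either $\delta(\Lambda)\geq2n+1$, or the set $T=\varphi(S(n,1))$ satisfies $k=2n+1$, $a=0$ and $\delta(T)=\delta(\Lambda)$.
\end{lemma}
\begin{proof}
Suppose that $\varphi(x)=\varphi(y)$ for distinct $x,y\in S(n,1)$. The $2n+1$ edges $\{x+z,y+z\}$ with $z\in S(n,1)$ form a disjoint union of paths in $S(n,2)$, and $\varphi$ is constant on each path. Thus
\[\delta(\Lambda)\geq|S(n,2)|-|\varphi(S(n,2))|\geq2n+1.\]
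Otherwise $\varphi$ is injective on $S(n,1)$, so $k=2n+1$ and $a=0$. Each nonzero vector of $S(n,2)$ is the sum of a unique multiset $\{x,y\}$ from $S(n,1)$, and $\varphi(x+y)=0$ only if $y=-x$. Therefore $|g\cap S(n,2)|$ equals $\rho(g)$ for $g\neq0$ and equals $1$ for $g=0$.
\end{proof}

We will prove Theorem \ref{th:lower} in the following form, which allows involutions.

\begin{theorem}\label{th:group}
If $k$ is sufficiently large, then $\delta(T)+a(T)/2>k/20$.
\end{theorem}

\section{Proof of the lower bound}\label{sec:lower}
Throughout this section we assume that $k$ is large and that
\begin{equation}\label{eq:assume}
\delta+a/2\leq k/20,
\end{equation}
and we look for a contradiction. All implied constants are absolute. By Lemma \ref{lm:basic}(a), $|G|=k^2/2+O(k)$.

The outline is as follows. As in \cite{LZ}, we study the numbers
\[X(b)=|\{(s,t)\in T\times T:2s+t=b\}|\]
modulo $3$. In the group ring notation of \cite{LZ}, these are the coefficients of $T^{(2)}T$. The second step of \cite{LZ}, a computation modulo $5$, depends on the tiling being exact. We replace it by an identity in $G$, obtained by summing over a partition of $T$. This idea is taken from \cite[Section 3.2]{CHL1}, where it is applied to exact tilings of radius at least $3$. The identity at $b$ involves only the points of $b-T$, so it survives for most $b$ under \eqref{eq:assume}. We then treat the three values of $k$ modulo $3$ in turn.

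Put
\[D=\{0\}\cup\{g\neq0:\rho(g)\neq1\},\]
so that $|D|\leq\delta+1$. Call $b\in G$ \emph{regular} if $b\notin D+T$. Call $b$ \emph{ordinary} if it is regular and not of the form $3t$ with $t\in T$. At most $k(\delta+2)\leq k^2/20+2k$ elements are not ordinary. So the number $R$ of ordinary elements satisfies
\begin{equation}\label{eq:R}
R\geq\frac9{20}k^2-O(k),\qquad\text{while}\qquad\sum_{b\in G}X(b)=k^2.
\end{equation}
Finally, let $\sigma=\sum_{t\in T}t$. As $T=-T$, we have $2\sigma=0$.

\begin{lemma}\label{lm:partition}
Let $b$ be regular, let $X=X(b)$, and let $(s_1,t_1),\dots,(s_X,t_X)$ be the solutions of $2s+t=b$ in $T\times T$.
\begin{enumerate}[label=(\alph*)]
\item We have $2s_i\notin D$ for all $i$, and the $t_i$ are distinct.
\item If $b$ is ordinary, then the $2X$ elements $s_i,t_i$ are distinct, $3$ divides $k+X$, and
\begin{equation}\label{eq:scalar}
\frac{k+X}3\,b=\sigma+s_1+\dots+s_X.
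\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
For every $t\in T$ we have $b-t\notin D$, so $\rho(b-t)=1$. This gives (a). It also shows that each $t\in T$ lies in exactly one multiset of three elements of $T$ with sum $b$. Hence the underlying sets of these multisets partition $T$.

If $b$ is ordinary, the multisets with a repeated element are exactly the $\{s_i,s_i,t_i\}$, and $s_i\neq t_i$. Let $m$ be the total number of multisets. Counting their entries gives $3m=k+X$, and adding up their entries gives \eqref{eq:scalar}.
\end{proof}

\begin{proposition}\label{prop:2}
Theorem \ref{th:group} is true for $k\equiv2\pmod3$.
\end{proposition}
\begin{proof}
Here $X(b)\equiv1\pmod3$ for ordinary $b$. Let $Z$ be the set of ordinary $b$ with $X(b)=1$. By \eqref{eq:R}, $k^2\geq|Z|+4(R-|Z|)$. Thus $|Z|\geq\frac4{15}k^2-O(k)\geq k^2/4$.

Put $m=(k+1)/3$. For $b=2s+t\in Z$, equation \eqref{eq:scalar} reads $mb=\sigma+s$. So multiplication by $m$ sends $Z$ into a set of size $k$. It follows that $|G[m]|\geq|Z|/k\geq k/4$, and hence $|mG|=O(k)$.

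Let $S\subseteq T$ be the set of all $s$ that occur in this way. Each $s$ occurs for at most $k$ elements $b$, so $|S|\geq k/4$. On the other hand $S-S\subseteq mG$, and Lemma \ref{lm:basic}(b) gives
\[|S|^2-|S|\leq2|mG|+2\delta=O(k).\]
This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:1}
Theorem \ref{th:group} is true for $k\equiv1\pmod3$.
\end{proposition}
\begin{proof}
Here $X(b)\equiv2\pmod3$ for ordinary $b$. Let $Z$ be the set of ordinary $b$ with $X(b)=2$. By \eqref{eq:R}, $k^2\geq2|Z|+5(R-|Z|)$, so $|Z|\geq\frac5{12}k^2-O(k)$. For $s\in T$, put $T_s=\{t\in T:2s+t\in Z\}$. Then $\sum_s|T_s|=2|Z|$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\sum_{s,u\in T}|T_s\cap T_u|\geq\frac{(2|Z|)^2}k\geq\frac{25}{36}k^3-O(k^2).
\end{equation}

Put $m=(k+2)/3$ and $\lambda=2m-1$. For $t\in T_s$, let $(s',t')$ be the other solution of $2s'+t'=2s+t$. By Lemma \ref{lm:partition},
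\begin{equation}\label{eq:partner}
s'=\lambda s+mt-\sigma\qquad\text{and}\qquad t'-t=2s-2s'\neq0.
\end{equation}

\textbf{Claim.} If $s,u\in T$ and $\lambda(s-u)\neq0$, then $|T_s\cap T_u|\leq6\delta+4$.

Let $M=\{mt:t\in T_s\cap T_u\}$. For each $\mu\in M$, both $\lambda s+\mu-\sigma$ and $\lambda u+\mu-\sigma$ lie in $T$, and their difference is $\lambda(s-u)$. Hence $|M|\leq2+2\delta$ by Lemma \ref{lm:basic}(b). Now keep $s$ fixed and let $t$ run over $T_s\cap T_u$. By \eqref{eq:partner}, the nonzero difference $t'-t$ is determined by $mt$, so it takes at most $|M|$ values. Applying Lemma \ref{lm:basic}(b) again, we get $|T_s\cap T_u|\leq2|M|+2\delta\leq6\delta+4$. This proves the claim.

Suppose that $G[\lambda]\neq G$. By Lemma \ref{lm:basic}(b), the number of pairs $(s,u)$ with $\lambda(s-u)=0$ is at most
\[k+2|G[\lambda]|+2\delta\leq k^2/2+O(k).\]
Each of these pairs contributes at most $k$ to the sum in \eqref{eq:CS}, and each other pair at most $3k/10+4$. The sum is therefore at most $\frac{13}{20}k^3+O(k^2)$. Since $\frac{13}{20}<\frac{25}{36}$, this is impossible.

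Thus $\lambda G=\{0\}$. Take any $s\in T$ and $t\in T_s$. Doubling the first equation of \eqref{eq:partner} gives $2s'=2mt=t$. By Lemma \ref{lm:partition}(a), $t=2s'\notin D$, so $t\neq0$ and $\rho(t)=1$. However, $\{s',s'\}$ and $\{t,0\}$ are different multisets with sum $t$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:0}
Theorem \ref{th:group} is true for $k\equiv0\pmod3$.
\end{proposition}
\begin{proof}
Here $X(b)\equiv0\pmod3$ for ordinary $b$. Put $m=k/3$ and
\[C=\{b\in G:mb=\sigma\}.\]
By \eqref{eq:scalar}, every ordinary $b\notin C$ has $X(b)\geq3$.

We first show that $C=G$. Otherwise $C$ is empty or a coset of a proper subgroup, so $\theta=|C|/|G|\leq1/2$. We have
\[\sum_{b\in C}X(b)=\theta k^2+O(k^{3/2}).\]
This is trivial if $C$ is empty. If $C=c+G[m]$, the left-hand side equals
\[\theta\sum_\chi\overline{\chi(c)}\,\chi(T)\sum_{s\in T}\chi(2s),\]
where $\chi$ runs over the $1/\theta$ characters that are trivial on $G[m]$, and the estimate follows from Lemma \ref{lm:basic}(c). Hence
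\[(1-\theta)k^2+O(k^{3/2})=\sum_{b\notin C}X(b)\geq3\Big(\frac{1-\theta}2-\frac1{20}\Big)k^2-O(k).\]
This forces $1-\theta\leq\frac3{10}+o(1)$, contrary to $\theta\leq1/2$. So $C=G$, which means that $\sigma=0$ and $mG=\{0\}$.

Suppose that an ordinary $b$ has $X(b)=3$. Then \eqref{eq:scalar} gives $b=s_1+s_2+s_3$. So $b-s_1=s_1+t_1=s_2+s_3$, which contradicts $\rho(b-s_1)=1$. Thus every ordinary $b$ has $X(b)=0$ or $X(b)\geq6$, and so $X(b)(X(b)-1)\geq5X(b)$. At most $k$ regular elements are not ordinary, and $x(x-1)\geq5x-9$ for all $x$. Therefore
\begin{equation}\label{eq:moment}
5\sum_{b\text{ regular}}X(b)\leq\sum_{b\text{ regular}}X(b)(X(b)-1)+9k.
\end{equation}

To estimate both sides, let $T_0=\{s\in T:2s\notin D\}$. Doubling is injective on $T_0$. There are $1+a$ elements $s\in T$ with $2s=0$. A nonzero $g\in D$ that is the double of an element of $T$ has $\rho(g)\geq2$, and it is the double of at most $\rho(g)\leq2(\rho(g)-1)$ elements of $T$. By \eqref{eq:assume},
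\[|T_0|\geq k-1-a-2\delta\geq\frac9{10}k-1.\]

The sum on the right of \eqref{eq:moment} counts ordered pairs of distinct solutions $(s,t)$, $(s',t')$ belonging to the same regular $b$. These satisfy $s,s'\in T_0$ and $t'-t=2s-2s'\neq0$. For fixed $s$, Lemma \ref{lm:basic}(b) leaves at most $2k+2\delta$ choices of $(t,t')$, and each choice determines $s'$. So this sum is at most $\frac{21}{10}k^2$.

For the left-hand side, suppose that $(s,t)\in T_0\times T$ and that $2s+t$ is not regular. Then $t'-t=2s-g\neq0$ for some $g\in D$ and $t'\in T$. For fixed $g$ there are again at most $2k+2\delta$ choices of $(t,t')$, and each determines $s$. Hence
\[\sum_{b\text{ regular}}X(b)\geq k|T_0|-(\delta+1)(2k+2\delta)\geq\frac{159}{200}k^2-O(k).\]
As $5\cdot\frac{159}{200}>\frac{21}{10}$, these two estimates contradict \eqref{eq:moment}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lower} and of the upper bound in Corollary \ref{cor:AC}]
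The three propositions prove Theorem \ref{th:group}, and Theorem \ref{th:lower} follows by Lemma \ref{lm:lattice}.

Given an abelian Cayley graph of degree $d$ and diameter $2$, let $T$ be its connection set together with $0$. Then $k=d+1$ and $T+T=G$. By Lemma \ref{lm:basic}(a) and Theorem \ref{th:group},
\[|G|=\frac{k^2+1}2-\Big(\delta+\frac a2\Big)<\frac{d^2}2+d+1-\frac d{20}.\qedhere\]
\end{proof}

\section{Construction of the coverings}\label{sec:upper}
We need a set $T=-T$ with $T+T=G$ and $|T|^2$ close to $2|G|$. A standard method, used for graphs in \cite{PZ} and for codes in the concatenating constructions of \cite{DMPW}, starts from a small set whose pairwise sums cover a group and multiplies its points by lines of a plane. The result is only about as efficient as the starting set.

We start instead from affine subspaces of a binary vector space, chosen so that their pairwise sums cover almost all of it with no waste (Lemma \ref{lm:tower}). These sums are far from direct, and Lemma \ref{lm:direct} makes them direct. Only then do we apply the standard method.

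Throughout this section, $q=2^{2^l}$ with $l\geq2$. The first lemma rests on the classical fact that the norm of a quadratic extension in characteristic $2$ is perfect nonlinear in the sense of Nyberg \cite{Nyberg}. We use it along a tower of fields, with a separate coordinate for every line.

\begin{lemma}\label{lm:tower}
There exist a vector space $E$ over $\F_2$ of dimension at most $q^2$, a subspace $E_0$ of index $q$, and affine subspaces $A_x\subseteq E$ for $x\in\F_q$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $|A_x+A_y|=2|E|/q^2\geq2$ whenever $x\neq y$.
\item The sets $A_x+A_y$ with $x\neq y$ cover $E\setminus E_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $0\leq j\leq l$, let $F_j$ be the subfield of $\F_q$ of order $q_j=2^{2^j}$. An \emph{$F_j$-line} with direction $v\neq0$ is a subset $u+F_jv$ of $\F_q$. Two distinct points lie on exactly one $F_j$-line. The only $F_l$-line is $\F_q$, and the $F_0$-lines are the pairs of points.

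For $1\leq j\leq l$, let $\mathcal L_j$ be the set of $F_j$-lines. For each $L\in\mathcal L_j$, fix $u,v$ with $L=u+F_jv$ and define
\[N_L:L\to F_{j-1},\qquad N_L(u+\xi v)=\xi^{1+q_{j-1}}.\]
Let
\[E=\F_q\oplus\bigoplus_{j=1}^l\ \bigoplus_{L\in\mathcal L_j}F_{j-1}.\]
We write its elements as $(z,(c_L))$, and let $E_0$ be the subspace $z=0$. Since $|\mathcal L_j|=q(q-1)/(q_j(q_j-1))$, we have
\[\dim E\leq2^l+q^2\sum_{j\geq1}\frac{2^{j-1}}{q_j(q_j-1)}\leq q^2.\]
For $x\in\F_q$, define
\[A_x=\{(x,(c_L))\in E: c_L=N_L(x)\text{ for every }L\text{ containing }x\}.\]
The coordinates $c_L$ with $x\notin L$ are free. Hence, for $x\neq y$, the sum $A_x+A_y$ consists of the elements $(x+y,(c_L))$ such that
\begin{equation}\label{eq:flat}
c_L=N_L(x)+N_L(y)\quad\text{for every }L\text{ containing both }x\text{ and }y.
\end{equation}
There is one such $L$ in each $\mathcal L_j$, so
\[\frac{|E|}{|A_x+A_y|}=q\,q_0q_1\cdots q_{l-1}=\frac{q^2}2.\]
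As $|\mathcal L_1|>1$, at least one coordinate of $A_x+A_y$ is free. This proves (a).

For (b), let $(z,(c_L))\in E$ with $z\neq0$. We construct a chain
\[\F_q=L_l\supset L_{l-1}\supset\dots\supset L_0\]
in which $L_j$ is an $F_j$-line with direction $z$. Suppose that $j\geq1$ and that $L=L_j$ has been found. With the fixed $u,v$ of $L$, write $z=\alpha v$, where $\alpha\in F_j^*$. Every $x\in L$ has the form $u+\mu z$ with $\mu\in F_j$. Putting $Q=q_{j-1}$, we get
\[N_L(x)+N_L(x+z)=\alpha^{1+Q}\big(\mu^{1+Q}+(\mu+1)^{1+Q}\big)=\alpha^{1+Q}(\mu^Q+\mu+1).\]
Here $\alpha^{1+Q}\in F_{j-1}^*$, and the trace $\mu\mapsto\mu^Q+\mu$ maps $F_j$ onto $F_{j-1}$ with kernel $F_{j-1}$. Therefore
\[L_{j-1}=\{x\in L:N_L(x)+N_L(x+z)=c_L\}\]
is an $F_{j-1}$-line with direction $z$.

The last line is a pair $L_0=\{x,y\}$ with $x+y=z$. For $1\leq j\leq l$, the member of $\mathcal L_j$ through $x$ and $y$ is $L_j$, and \eqref{eq:flat} holds for it because $x\in L_{j-1}$. Thus $(z,(c_L))\in A_x+A_y$.
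\end{proof}

The $\binom q2$ sums in Lemma \ref{lm:tower} have total size $(1-1/q)|E|$, so they in fact partition $E\setminus E_0$.

\begin{lemma}\label{lm:direct}
Let $A_1,\dots,A_q$ be affine subspaces of a vector space $E$ over $\F_2$. Suppose that all the sums $A_i+A_j$ with $i\neq j$ have the same dimension $h\geq1$. Then there exist a vector space $P$ over $\F_2$ of dimension $(4q+1)h$ and subsets $B_1,\dots,B_q$ of $E\times P$ such that
\[|B_i|^2=2^h|P|\qquad\text{and}\qquad B_i+B_j=(A_i+A_j)\times P\quad\text{for }i\neq j.\]
\end{lemma}
\begin{proof}
Let $P_t$ denote the space of polynomials over $\F_2$ of degree less than $t$. Put $w=2qh$ and $P=P_{2w+h}$.

We first choose irreducible polynomials $g_1,\dots,g_q$ of degree $w$ such that the sum $g_1P_h+\dots+g_qP_h$ is direct. Suppose that $g_1,\dots,g_{i-1}$ have been chosen, and let $W=\sum_{j<i}g_jP_h$. Then $|W|\leq2^{qh}$. A nonzero element of $W$ has degree less than $w+h\leq2w$, so it has at most one irreducible factor of degree $w$. The number of irreducible polynomials of degree $w$ is at least $2^w/(2w)>2^{qh}$. So we may take for $g_i$ one that divides no nonzero element of $W$. Then $g_iP_h\cap W=\{0\}$, and $g_i$ differs from the earlier choices.

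Let $V_i=g_iP_{w+h}\subseteq P$. For $i\neq j$, the intersection $V_i\cap V_j=g_ig_jP_h$ has dimension $h$. Comparing dimensions, we get $V_i+V_j=P$. Moreover, for fixed $i$, the sum of the subspaces $V_i\cap V_j$ over $j\neq i$ is direct.

Write $A_i=a_i+U_i$, where $U_i$ is a linear subspace. For each pair $i<j$, choose a linear isomorphism from $V_i\cap V_j$ onto $U_i+U_j$. By splitting the images of a basis, write it as $f_{ij}+f_{ji}$, where $f_{ij}$ is a linear map into $U_i$ and $f_{ji}$ is a linear map into $U_j$. By the directness just noted, there is a linear map $f_i:V_i\to U_i$ extending $f_{ij}$ for all $j\neq i$. Define
\[B_i=\{(a_i+f_i(v),v):v\in V_i\}.\]
Then $|B_i|^2=2^{2w+2h}=2^h|P|$, and $B_i+B_j\subseteq(A_i+A_j)\times P$.

Conversely, write any element of $P$ as $v+v'$ with $v\in V_i$ and $v'\in V_j$. For every $z\in V_i\cap V_j$, the elements of $B_i$ and $B_j$ lying over $v+z$ and $v'+z$ have sum
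\[\big(a_i+a_j+f_i(v)+f_j(v')+(f_{ij}+f_{ji})(z),\ v+v'\big).\]
As $z$ varies, the first entry runs over all of $A_i+A_j$.
\end{proof}

\begin{proposition}\label{prop:cover}
There exist a vector space $K$ over $\F_2$ of odd dimension at most $5q^3$ and subsets $B_1,\dots,B_{q+2}$ of $K$ such that $K=\bigcup_{i<j}(B_i+B_j)$ and
\[\beta:=\sum_{i=1}^{q+2}|B_i|\leq\big(1+2q^{-1/2}\big)\sqrt{2|K|}.\]
Consequently, let $F$ be a finite field with $|F|>q$, and let $\ell_1,\dots,\ell_{q+2}$ be distinct one-dimensional subspaces of $F^2$. Then
\begin{equation}\label{eq:T}
G=K\times F^2\qquad\text{and}\qquad T=\bigcup_{i=1}^{q+2}(B_i\times\ell_i)
\end{equation}
satisfy $T=-T$, $T+T=G$ and $|T|\leq\beta|F|$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{lm:direct} to the subspaces of Lemma \ref{lm:tower}, and put $K=E\times P$. Then $\dim K\leq(4q+2)q^2\leq5q^3$. As $2^h=2|E|/q^2$, each of $B_1,\dots,B_q$ has size $\sqrt{2|K|}/q$. In particular $2|K|$ is a square, so $\dim K$ is odd.

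The pairwise sums of these $q$ sets cover the complement of the subspace $H=E_0\times P$, which has index $q$ in $K$. Write $H=B_{q+1}\oplus B_{q+2}$ with subspaces whose dimensions differ by at most $1$. Then
\[|B_{q+1}|+|B_{q+2}|\leq(1+\sqrt2)\sqrt{|K|/q}\leq2q^{-1/2}\sqrt{2|K|},\]
which gives the bound for $\beta$. The last assertion holds because $B_i=-B_i$, $\ell_i=-\ell_i$, and $\ell_i+\ell_j=F^2$ for $i\neq j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:upper} and of the lower bound in Corollary \ref{cor:AC}]
We may assume that $n$ is large. Let $q=2^{2^l}$ be the largest number of this form with $6q^3\leq\log_2n$. Then $6q^6>\log_2n$, so $q^{-1/2}=O((\log n)^{-1/12})$. Take $K$ and $\beta$ from Proposition \ref{prop:cover}, and note that $\beta\leq2^{3q^3}\leq\sqrt n$.

Let $p$ be the largest prime with $(p+1)\beta\leq2n$. Since $2n/\beta\geq2\sqrt n$, the prime number theorem with its classical error term gives
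\[p\beta=2n\big(1-O(1/\log n)\big).\]
In particular, $p>q$ and $p$ is odd. Define $G$ and $T$ by \eqref{eq:T} with $F=\F_p$. Then
\begin{equation}\label{eq:order}
|G|=|K|p^2\geq\frac{(p\beta)^2}{2(1+2q^{-1/2})^2}=2n^2\Big(1-O\big((\log n)^{-1/12}\big)\Big).
\end{equation}

The set $T$ is a union of at most $\beta(p+1)/2\leq n$ sets of the form $\{t,-t\}$. Send the standard basis vectors of $\Z^n$ to one representative of each, and any remaining basis vectors to $0$. The resulting homomorphism maps $S(n,2)$ onto $G$, because $T+T=G$. Its kernel has index $|G|$ and gives a lattice covering. By \eqref{eq:order}, this covering has the required density.

For the corollary, take $n=\lfloor d/2\rfloor$. The set $T\setminus\{0\}$ has at most $d$ elements and contains at most $\beta$ of the $|K|-1>\beta$ involutions of $G$. By adding at most one involution and some pairs $\{g,-g\}$ with $2g\neq0$, we enlarge it to a connection set of size exactly $d$. The Cayley graph has diameter $2$, and its order is given by \eqref{eq:order}.
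\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:code}]
For large odd $m$, let $q=2^{2^l}$ be largest with $10q^3\leq m$, so that $q\to\infty$ with $m$. Take $K$ from Proposition \ref{prop:cover}. Then $t=(m-\dim K)/2$ is an integer, and $t\geq m/4$. With $F=\F_{2^t}$, equation \eqref{eq:T} gives a subset $T$ of $G\cong\F_2^m$ such that
\[T+T=G\qquad\text{and}\qquad|T|\leq(1+2q^{-1/2})2^{(m+1)/2}.\]
The nonzero elements of $T$ are the columns of a parity check matrix of a code with codimension $m$ and covering radius $2$. Its density is at least $1$ and at most $1+o(1)$.
\end{proof}

\begin{remark}
Our results place the least defect of a lattice in $\Z^n$ between $n/10$ and $O(n^2(\log n)^{-1/12})$ for large $n$. They do not determine its order of growth, and we have not optimized the constants $1/10$ and $1/12$. The lattices of Theorem \ref{th:upper} contain many short vectors, so they say nothing about packings. For lattice packings by $S(n,2)$, the best asymptotic density known to us is $2/3$ \cite{XiaoZhou}, and we do not know whether it can tend to $1$. Nor do we know whether Theorem \ref{th:upper} holds with a cyclic quotient $\Z^n/\Lambda$, or for any fixed radius $r\geq3$.
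\end{remark}

\end{document}
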